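\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,thm-restate}
\usepackage[ruled,lined,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}

\newcommand{\opt}{{\rm OPT}}
\newcommand{\sav}{{\rm sav}}
\newcommand{\val}{{\rm val}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gpp}{\textsc{GP2P}}
\newcommand{\cst}{\textsc{CapSoT}}

\title{Constant Approximations for Generalized Point-to-Point Connection\\ and Capacitated Sum of Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \textsf{Generalized Point-to-Point Connection} problem, every vertex of an edge-weighted graph has a positive or negative charge, and the goal is to buy a cheapest set of edges so that every connected component has non-negative total charge. The problem generalizes both Steiner Forest and $k$-MST. The best known polynomial-time approximation factor was $O(\log n)$. We give a deterministic $8$-approximation.

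More generally, consider any constraint on components that is preserved by disjoint unions. We show that an $\alpha$-approximation for instances with one violating component yields an $(\alpha+O(\sqrt{\alpha}))$-approximation for all instances (previously a logarithmic factor was lost). We also obtain a constant approximation for partitioning a metric into at most $k$ clusters of at most $U$ points each, so as to minimize the total length of their spanning trees.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

Many problems in network design ask for a cheapest subgraph all of whose connected components are acceptable in some sense. Steiner Forest, $T$-join and exact tree partition are examples. Goemans and Williamson~\cite{GW95}, building on~\cite{AKR95}, gave a $2$-approximation for a large class of such constraints. Their theorem needs symmetry: the complement of an acceptable set must be acceptable. Symmetry fails as soon as some resource is in surplus, because the algorithm must then also decide which part of the resource to leave unused.

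The basic problem of this kind is \textsf{Generalized Point-to-Point Connection} (\gpp), also called Unbalanced Point-to-Point Connection. We are given a graph $G=(V,E)$ on $n$ vertices, edge costs, and an integer charge $\phi(v)$ for every vertex. Positive charges are supplies and negative charges are demands. The goal is a cheapest edge set in which every component has non-negative total charge, that is, a cheapest network over which all demands can be met. The problem arose from work on shift design~\cite{DGK07,HKKN16}.

\paragraph*{Balanced and unbalanced supply.}
Two special cases admit $2$-approximations. The first is the balanced case $\phi(V)=0$~\cite{GW95}, which contains Steiner Forest.\footnote{Give the two terminals of the $i$-th pair the charges $2^i$ and $-2^i$.} The second is the case of a single negative vertex, which is the weighted form of $k$-MST~\cite{Gar05,JMP00}.

For the general case, Hajiaghayi, Khandekar, Kortsarz and Nutov~\cite{HKKN16} obtained an $O(\log n)$-approximation using tree embeddings and dynamic programming. Friggstad, Salavatipour and Sun~\cite{FSS25} made the running time polynomial for arbitrary charges, and gave constant factors in special cases, such as a bounded number $\tau$ of negative vertices. Nutov and Vaknin~\cite{NV25} gave a deterministic $O(\log\tau)$-approximation, and a constant approximation in time $2^{O(\tau)}n^{O(1)}$. To the best of our knowledge, the existence of a polynomial-time constant approximation has been open since~\cite{HKKN16}. The main result of this paper settles the question (see Table~\ref{tb:results} for previous and new results).

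\begin{restatable}[Main Theorem]{theorem}{MainThm}\label{thm:main}
There is a deterministic polynomial-time $8$-approximation algorithm for \gpp.
\end{restatable}

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Case} & \textbf{Approx.\ factor} & \textbf{Run time} & \textbf{Reference}\\ \hline
\multicolumn{4}{|c|}{\textsf{Generalized Point-to-Point Connection}}\\ \hline
$\phi(V)=0$ & $2$ & polynomial & \cite{GW95}\\
$\tau=1$ & $2$ & polynomial & \cite{Gar05,JMP00}\\
general & $O(\log n)$ & polynomial & \cite{HKKN16,FSS25,NV25}\\
general & $O(1)$ & $2^{O(\tau)}n^{O(1)}$ & \cite{NV25}\\
general & $\mathbf{8}$ & polynomial & Theorem~\ref{thm:main}\\ \hline
\multicolumn{4}{|c|}{\textsf{Mergeable Forest}}\\ \hline
general & $O(\alpha\log\tau)$ & polynomial & \cite{NV25}\\
general & $(\sqrt\alpha+\sqrt2)^2+\varepsilon$ & polynomial & Theorem~\ref{thm:merge}\\ \hline
\multicolumn{4}{|c|}{\textsf{Capacitated Sum of Trees}}\\ \hline
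$n=kU$ & $4$ & polynomial & \cite{GW95}\\
general & $O(\log n)$ & polynomial & via \cite{FRT04}\\
general & $O(1)$ & polynomial & Theorem~\ref{thm:cst}\\ \hline
\end{tabular}
\caption{\small Previous and new results. Here $\tau$ is the number of vertices that violate the constraint on their own, and $\alpha$ is the factor available when only one component violates it.}
\label{tb:results}
\end{table}

\subsection{Other Component Constraints}

Suppose that every vertex set is either \emph{good} or \emph{bad}, and that a disjoint union of good sets is good. Borrowing a term from clustering~\cite{AS21}, we call such a constraint \emph{mergeable}. The bad sets then form a disjointness-compliable family in the terminology of~\cite{NV25}. This is the setting of~\cite{GW95} with symmetry dropped. In the \textsf{Mergeable Forest} problem we want a cheapest edge set all of whose components are good.

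The problem can be hard even when just one component is bad, as it then still contains Group Steiner Tree. We call this special case the \emph{repair problem} (Definition~\ref{def:repair}). Nutov and Vaknin~\cite{NV25} reduced the general problem to it at the loss of a factor $O(\log\tau)$. We show that almost nothing needs to be lost.

\begin{restatable}[Mergeable Constraints]{theorem}{MergeThm}\label{thm:merge}
Suppose that the repair problem of a mergeable constraint has a polynomial-time $\alpha$-approximation. Then for every rational $\theta\in(0,1)$, \textsf{Mergeable Forest} has a polynomial-time $\left(\frac{2}{\theta}+\frac{\alpha}{1-\theta}\right)$-approximation. In particular, the factors $2\alpha+4$ and $(\sqrt\alpha+\sqrt2)^2+\varepsilon$ are achievable, for any $\varepsilon>0$.
\end{restatable}

\begin{restatable}{corollary}{AppCor}\label{cor:apps}
The following versions of \textsf{Mergeable Forest} can be approximated in polynomial time.
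\begin{enumerate}
\item \emph{Several resources.} Charges are vectors in $\mathbb{Z}^d$, and every component must be non-negative in every coordinate. The factor is $4d+4$.
\item \emph{Fairness.} There are $q$ colors, and in every component the fraction of color $j$ must lie in a given interval $[a_j,b_j]$. The factor is $8q+4$.
\item \emph{Individual quotas.} Vertices have non-negative weights, and the component of each vertex $v$ must have weight at least a given number $q_v$. The factor is $8$.
\end{enumerate}
\end{restatable}

\subsection{Capacitated Sum of Trees}

In uniform capacitated clustering we partition $n$ points of a metric space into at most $k$ clusters, each with at most $U$ points. Filtser and Gadekar~\cite{FG24} study this constraint, in FPT time, when a cluster pays its radius or its diameter. In \textsf{Capacitated Sum of Trees} (\cst), a cluster instead pays the length of its minimum spanning tree. Up to a factor of $2$, this is the problem of serving all points by $k$ closed routes with at most $U$ stops each.

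If $n=kU$, then every cluster is full and a $4$-approximation is known~\cite{GW95}. Once there is spare capacity, the problem contains \gpp\ with polynomially bounded charges, up to a factor of $2$.\footnote{Take the shortest path metric, $k=|V|$ and $U>\sum_v|\phi(v)|$, and replace each $v$ by $U-\phi(v)$ co-located points. A set of $j$ original vertices needs $j$ clusters if its charge is non-negative, and $j+1$ otherwise. Now apply Lemma~\ref{lem:forest}.} The best factor we are aware of is the $O(\log n)$ given by tree embeddings~\cite{FRT04}. Theorem~\ref{thm:merge} does not apply, since the bound $k$ couples the components, but its method does.

\begin{restatable}[Capacitated Trees]{theorem}{CstThm}\label{thm:cst}
There is a deterministic polynomial-time $O(1)$-approximation algorithm for \cst. It violates neither the capacity $U$ nor the number of clusters $k$.
\end{restatable}

The constant in our proof is $5848$, and we have not tried to optimize it.

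\section{Overview of Techniques}\label{sec:tech}

Our starting point is the exchange idea of Filtser and Gadekar~\cite{FG24}. To handle an unknown optimal cluster, they compute a locally best substitute for it, namely a densest ball. The substitute may take points from other optimal clusters. Those clusters are compensated out of the optimal cluster that was replaced, so a feasible completion survives. Their algorithm guesses how each substitute meets the optimum, which makes the running time exponential in $k$. We use none of their lemmas, but we follow the same plan of substitution and exchange. The new ingredient is a way to do without the guesses.

\textit{Notations.} For $S\subseteq V$, let $E[S]$ be the set of edges inside $S$, and let $\partial S$ be the set of edges with exactly one endpoint in $S$. For $z\in\mathbb{R}^E$ we write $z(A)=\sum_{e\in A}z_e$ and $c(z)=\sum_e c_ez_e$. The indicator vector of an edge set $T$ is $\one_T$, and $c(T)=c(\one_T)$. Given a partition $\cP$ of $S$ and $A\subseteq E[S]$, we denote by $\cP\vee A$ the partition obtained by merging parts along the edges of $A$. The graph $G[S]/\cP$ is obtained from $G[S]$ by contracting each part into a node.

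\subsection{Generalized Point-to-Point Connection}

Let $T$ be an optimal solution. Suppose that we have bought some edges, and that a set $S$ contains exactly one negative component. Our substitute is an approximately cheapest tree that brings it enough supply from within $S$. We can find one with a $k$-MST algorithm. There are two cases.

\textit{Case 1: No edge of $T$ leaves $S$.} We say that $S$ is \emph{closed}. The edges of $T$ inside $S$ do the same job as our tree, so they pay for it. They are never needed again, and we discard them.

\textit{Case 2: Exchange.} If an edge of $T$ leaves $S$, then our tree may have taken supply that $T$ sends elsewhere. We keep the edges of $T$. Whoever lost supply is now connected, through our tree, to the supply that $T$ had intended for us. Feasibility survives, but nobody pays for our tree.

We therefore want to work in sets that are usually closed. Think of a vector $x\in[0,1]^E$ as the edge marginals of a random optimal solution, and fix a threshold $\theta$.

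\textbf{Letting a fractional solution guess.} Vertices that are $\theta$-connected in $x$ can be joined by a Steiner forest of cost $2c(x)/\theta$. We call the resulting groups \emph{cores}. A Gomory--Hu tree of $x$ places the cores in a laminar family of \emph{regions} $S$ with $x(\partial S)<\theta$. Each region is thus closed with probability more than $1-\theta$. If we process the regions from the bottom up, then each has at most one negative component when its turn comes, namely its core.

\textbf{Making progress when the guess is wrong.} We do not know the marginals of an optimal solution. However, the exchange argument proves a \emph{linear} inequality for every feasible $T$. If $x$ satisfies it, then our trees are cheap. Otherwise we pass it to the ellipsoid method and receive a new $x$.

\subsection{Capacitated Sum of Trees}

Here a component needs $\lceil \text{size}/U\rceil$ clusters, and joining components saves a cluster whenever their unused capacities add up to $U$. No particular component has to be joined to anything. We put a price on clusters, and in each region we greedily buy every saving that is cheap relative to this price.

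If the greedy algorithm saves only a few clusters in a region, we compare it with $T$ directly. If it saves many, we show that it saves far more than $T$ typically does there. For this we find a small collection of components that holds much of the unused capacity behind \emph{every} cheap saving. Apart from the core, $T$ can reach these components only by entering a smaller region, which it rarely does. Finally, we combine the solutions for two prices to meet the bound $k$.

\section{Further Related Work}

The standard cut relaxation of \gpp\ has integrality gap $\Omega(n)$ already on a star.\footnote{Take a center of charge $-q$ and $2q$ leaves of charge $1$, with unit costs. The optimum is $q$, but putting $1/(q+1)$ on each edge covers every negative set.} Generating stronger inequalities from failed rounding attempts is the \emph{round-or-cut} method of Carr, Fleischer, Leung and Phillips~\cite{CFLP00}. It has been used for capacitated facility location~\cite{ASS17} and for center problems with outliers~\cite{CN19}, among others. Connecting everything above a fractional threshold is standard for prize-collecting problems~\cite{BGSW93}. Joining negative vertices and then solving a single-root problem also underlies the algorithms of~\cite{FSS25,NV25} for small $\tau$. Combining the solutions for two prices follows~\cite{JV01,CRW04}.

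For \textbf{capacitated routes} with an opening cost in place of the bound $k$, Traub and Tr\"obst~\cite{TT22} give a $(2+\frac27)$-approximation. For \textbf{Sum of Radii} without capacities, see the polynomial-time algorithm of~\cite{BERW24} and the FPT approximation scheme of~\cite{GGY26}. FPT approximations are also known under capacities~\cite{FG24} and under mergeable constraints~\cite{Gad26}. Our proof of Theorem~\ref{thm:cst} does not cover the radius objective, because one ball can reach into many regions while paying only once.

\section{Preliminaries}

\subsection{Problems}

Throughout, $G=(V,E)$ is an undirected graph with costs $c:E\to\mathbb{Z}_{\ge0}$. The components of $F\subseteq E$ are the vertex sets of the components of $(V,F)$, including isolated vertices. We assume that all instances are feasible.

\begin{definition}[\textsf{Mergeable Forest} and \gpp]
We are given $G$, $c$, and a polynomial-time test that classifies subsets of $V$ as good or bad, such that the union of two disjoint good sets is good. An edge set is \emph{feasible} if all its components are good. The goal is a feasible edge set of minimum cost. In \gpp\ we are given $\phi:V\to\mathbb{Z}$, and $K$ is good if $\phi(K)\ge0$.
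\end{definition}

\begin{definition}[Repair problem]\label{def:repair}
We are given $S\subseteq V$ and a partition $\cP$ of $S$ with exactly one bad part. A \emph{repair} is a set $A\subseteq E[S]$ such that all parts of $\cP\vee A$ are good. An $\alpha$-approximation, for a given rational $\alpha\ge1$, returns a repair of at most $\alpha$ times the minimum cost, or correctly reports that there is none.
\end{definition}

\begin{definition}[\cst]
The graph $G$ is complete and $c$ satisfies the triangle inequality. Given positive integers $k,U\le n$, the goal is to partition $V$ into at most $k$ clusters of size at most $U$, minimizing the sum of the costs of their minimum spanning trees.
\end{definition}

\subsection{Known tools}

\begin{fact}[Steiner forest \cite{AKR95,GW95}]\label{fact:sf}
Given pairs of vertices, one can find in polynomial time an edge set $H$ connecting every pair, such that $c(H)\le 2c(z)$ for every $z\ge0$ that has $z(\partial S)\ge1$ whenever $S$ separates a pair.
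\end{fact}

\begin{fact}[Cut trees \cite{GH61}]\label{fact:gh}
Given rational $x\ge0$, one can find in polynomial time a tree $\Gamma$ on $V$ with the following property. For each edge $uv$ of $\Gamma$, the two components of $\Gamma-uv$ form a minimum $u$--$v$ cut of $G$ under the capacities $x$.
\end{fact}

\begin{fact}[Quota trees \cite{Gar05,JMP00}]\label{fact:quota}
Given a graph with non-negative edge costs, non-negative integer vertex weights, a root and a quota, consider the trees that contain the root and have weight at least the quota. In deterministic polynomial time one can find such a tree of at most twice the minimum cost, or report that none exists.\footnote{For polynomially bounded weights this is Garg's $k$-MST theorem, after representing weights by pendant vertices at cost zero. Larger weights are handled as in~\cite{JMP00}, by keeping these vertices implicit. Section~\ref{sec:cst} uses only weights below $n$.}
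\end{fact}

\begin{fact}[Ellipsoid method \cite{GLS88}]\label{fact:gls}
Given a separation oracle for a polytope $K\subseteq\mathbb{R}^E$ with $0/1$ vertices, whose answers have polynomial encoding length, one can find a point of $K$ or decide that $K=\emptyset$ in oracle-polynomial time.
\end{fact}

\subsection{Preliminary claims}

\subsubsection{Cores and regions}

\begin{lemma}\label{lem:regions}
Given rational $x\in[0,1]^E$ and $\theta\in(0,1)$, we can compute in polynomial time a partition of $V$ into \emph{cores}, a laminar family of \emph{regions} that includes $V$, and an edge set $H$, such that:
\begin{enumerate}
\item every region $S$ is the disjoint union of one core $R_S$ and of its \emph{children}, the maximal regions properly contained in $S$;
\item $x(\partial S)<\theta$ for every region $S$;
\item every core lies in one component of $H$, and $c(H)\le 2c(x)/\theta$.
\end{enumerate}
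\end{lemma}
\begin{proof}
Root the tree $\Gamma$ of Fact~\ref{fact:gh} arbitrarily. Call an edge of $\Gamma$ \emph{heavy} if its cut has capacity at least $\theta$. The cores are the components of the heavy edges. The region of a core consists of its topmost vertex and all descendants of that vertex. This gives item 1. We have $\partial V=\emptyset$, and every other region is one side of the cut of an edge that is not heavy. This gives item 2. Finally, every cut separating the endpoints of a heavy edge has capacity at least $\theta$. Item 3 follows from Fact~\ref{fact:sf}, applied to these pairs with $z=x/\theta$.
\end{proof}

Both of our algorithms are \emph{bottom-up} in the following sense. They maintain a partition $\cP$ of $V$, initially the partition into cores. They visit every region $S$ after its children, choose some $A_S\subseteq E[S]$, and replace $\cP$ by $\cP\vee A_S$. Every region visited before $S$ is contained in a child of $S$ or is disjoint from $S$. Together with Lemma~\ref{lem:regions}, this gives the following.

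\begin{observation}\label{obs:bottomup}
When $S$ is reached, it is a union of parts of $\cP$. Let $\cP_S$ denote the set of these parts. Then $R_S\in\cP_S$, and every other part of $\cP_S$ lies in a child of $S$. At the end, every component of $H\cup\bigcup_SA_S$ is a union of parts of $\cP$.
\end{observation}

The next definition is used only in the analysis.

\begin{definition}[Closed region, share]
Fix an edge set $T$. A region $S$ is \emph{closed} if $T\cap\partial S=\emptyset$. The \emph{share} $T_S$ of a closed region $S$ consists of the edges of $T\cap E[S]$ that do not lie inside any smaller closed region.
\end{definition}

\begin{observation}\label{obs:shares}
The shares of the closed regions partition $T$. No edge of $T_S$ has an endpoint in a closed region properly contained in $S$.
\end{observation}

The first statement holds because the regions are laminar and $V$ is closed. The second holds because an edge of $T$ with one endpoint in a closed region has both endpoints there.

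\subsubsection{Rounding or cutting}

\begin{lemma}\label{lem:roc}
Let $\cT$ be a non-empty family of edge sets, let $\opt=\min_{T\in\cT}c(T)$, let $\val$ be a function on edge sets, and let $\beta>0$. Suppose that a polynomial-time procedure, given rational $x\in[0,1]^E$, returns one of the following:
\begin{itemize}
\item[(a)] an edge set $F$ with $\val(F)\le\beta\, c(x)$;
\item[(b)] a linear inequality that is violated by $x$ and satisfied by $\one_T$ for all $T\in\cT$, with encoding length polynomial in the size of the instance alone.
\end{itemize}
Then we can find in polynomial time an edge set $F$ with $\val(F)\le\beta\cdot\opt$.
\end{lemma}
\begin{proof}
For an integer $B$, let $K_B$ be the convex hull of $\{\one_T : T\in\cT,\ c(T)\le B\}$. Run the algorithm of Fact~\ref{fact:gls} on $K_B$. If a query $x$ violates $0\le x\le1$ or $c(x)\le B$, answer with that inequality. Otherwise call the procedure. In case (b), its inequality separates $x$ from $K_B$. In case (a), stop and declare that $B$ \emph{succeeds}; we then have $\val(F)\le\beta B$. If the algorithm ends with a point of $K_B$, call the procedure on that point, where only (a) is possible.

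Thus every $B\ge\opt$ succeeds. A binary search in $\{0,\dots,c(E)\}$ finds a successful $B$ such that $B=0$ or $B-1$ fails. This $B$ is at most $\opt$.
\end{proof}

\section{Mergeable Constraints}\label{sec:merge}

We first prove Theorem~\ref{thm:merge}, and then derive Theorem~\ref{thm:main} and Corollary~\ref{cor:apps} from it.

\MergeThm*

Algorithm~\ref{algo:merge} is the procedure required by Lemma~\ref{lem:roc}. After choosing the sets $A_S$, it tests $x$ against the following inequality in the variables $z\in\mathbb{R}^E$. The sum is over all regions.
\begin{equation}\label{eq:merge}
\sum_S c(A_S)\,\bigl(1-z(\partial S)\bigr)\ \le\ \alpha\, c(z).
\end{equation}

\begin{algorithm}[h]
\caption{Rounding or cutting for \textsf{Mergeable Forest}}\label{algo:merge}
\KwData{An instance, $x\in[0,1]^E$, and $\theta\in(0,1)$}
\KwResult{A feasible edge set, or an inequality violated by $x$}
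Compute the cores, the regions and $H$ by Lemma~\ref{lem:regions}\;
$\cP\leftarrow$ the partition into cores\;
\ForEach{region $S$, children first}{
  $A_S\leftarrow\emptyset$\;
  \If{$R_S$ is bad}{
    \lIf{$(S,\cP_S)$ has no repair}{\Return the inequality $z(\partial S)\ge1$}
    $A_S\leftarrow$ an $\alpha$-approximate repair of $(S,\cP_S)$\;
  }
  $\cP\leftarrow\cP\vee A_S$\;
}
\lIf{$x$ violates \eqref{eq:merge}}{\Return the inequality \eqref{eq:merge}}
\Return $F=H\cup\bigcup_SA_S$\;
\end{algorithm}

\subsection{Analysis}

\begin{lemma}[Invariant]\label{lem:invariant}
When a region $S$ is reached, all parts of $\cP_S$ other than $R_S$ are good. When its iteration is completed, all parts of $\cP$ inside $S$ are good.
\end{lemma}
\begin{proof}
We use induction on the order of the visits. By Observation~\ref{obs:bottomup}, a part of $\cP_S$ other than $R_S$ lies in a child of $S$. It has not changed since that child was completed, so it is good. If $R_S$ is good, we are done. Otherwise $(S,\cP_S)$ is an instance of the repair problem, and the repair makes all parts good.
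\end{proof}

The next lemma is the exchange argument. The share of $S$ omits all edges inside smaller closed regions, and keeps the other edges of $T$ in $S$, even where the algorithm has already made a repair. These edges suffice, whatever the earlier repairs have taken.

\begin{lemma}[Exchange]\label{lem:exchange}
Let $T$ be feasible, and let $S$ be a region that the algorithm reaches and that is closed for $T$. Then all parts of $\cP_S\vee T_S$ are good.
\end{lemma}
\begin{proof}
Let $S_1,\dots,S_j$ be the maximal closed regions properly contained in $S$. They are pairwise disjoint, though they need not be children of $S$. We partition $S$ into good pieces of two kinds.
\begin{itemize}
\item Inside each $S_i$, take the parts of $\cP$ at the moment when $S_i$ was completed. They are good by Lemma~\ref{lem:invariant}. Since $\cP$ only becomes coarser, each of them lies in one part of $\cP_S$.
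\item The set $S\setminus\bigcup_iS_i$ is a union of components of $T$, because $S$ and all $S_i$ are closed. Take these components. They are good because $T$ is feasible, and all their edges belong to $T_S$.
\end{itemize}
Every piece lies in a single part of $\cP_S\vee T_S$. Hence every part of $\cP_S\vee T_S$ is a disjoint union of good pieces, and is good.
\end{proof}

\begin{lemma}\label{lem:valid}
Every inequality returned by Algorithm~\ref{algo:merge} is violated by $x$ and is satisfied by $\one_T$ for every feasible $T$.
\end{lemma}
\begin{proof}
Suppose that $(S,\cP_S)$ has no repair. By Lemma~\ref{lem:exchange}, $S$ is not closed for any feasible $T$, so $\one_T(\partial S)\ge1$. On the other hand, $x(\partial S)<\theta<1$.

Inequality \eqref{eq:merge} is returned only if $x$ violates it. Fix a feasible $T$. If $S$ is not closed, then $1-\one_T(\partial S)\le0$. If $S$ is closed, then either $A_S=\emptyset$, or $T_S$ is a repair of $(S,\cP_S)$ by Lemma~\ref{lem:exchange}. In both cases $c(A_S)\le\alpha\, c(T_S)$. By Observation~\ref{obs:shares},
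\[
\sum_Sc(A_S)\bigl(1-\one_T(\partial S)\bigr)\le\sum_{S\text{ closed}}c(A_S)\le\alpha\sum_{S\text{ closed}}c(T_S)=\alpha\, c(T).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cost}
If Algorithm~\ref{algo:merge} returns an edge set $F$, then $F$ is feasible and $c(F)\le\left(\frac2\theta+\frac{\alpha}{1-\theta}\right)c(x)$.
\end{lemma}
\begin{proof}
All parts of the final $\cP$ are good, by Lemma~\ref{lem:invariant} for the region $V$. By Observation~\ref{obs:bottomup}, the components of $F$ are disjoint unions of these parts, so $F$ is feasible. The vector $x$ satisfies \eqref{eq:merge}, and $x(\partial S)<\theta$ for all regions. Hence $(1-\theta)\sum_Sc(A_S)\le\alpha\, c(x)$. Finally, $c(H)\le2c(x)/\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:merge}}

There are at most $n$ regions, so Algorithm~\ref{algo:merge} runs in polynomial time. The coefficients of its inequalities are formed from $\alpha$ and sums of edge costs, so their encoding length is polynomial independently of $x$. Let $\cT$ be the family of feasible edge sets. Put $\val(F)=c(F)$ for feasible $F$, and $\val(F)=\infty$ otherwise. By Lemmas~\ref{lem:valid} and~\ref{lem:cost}, Lemma~\ref{lem:roc} applies with $\beta=\frac2\theta+\frac\alpha{1-\theta}$.

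The choice $\theta=\frac12$ gives $2\alpha+4$. A rational $\theta$ close enough to $\sqrt2/(\sqrt\alpha+\sqrt2)$ gives $(\sqrt\alpha+\sqrt2)^2+\varepsilon$. \qed

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:apps}}

\MainThm*
\begin{proof}
Charges add up, so the constraint is mergeable. Consider a repair instance $(S,\cP)$ with bad part $R$. In $G[S]/\cP$, take $R$ as the root with weight $0$, give every other part $K$ the weight $\phi(K)\ge0$, and set the quota to $-\phi(R)$. Every tree that contains the root and meets the quota is a repair. Conversely, every repair contains such a tree. Fact~\ref{fact:quota} therefore gives $\alpha=2$, and Theorem~\ref{thm:merge} gives the factor $2\alpha+4=8$. All steps are deterministic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
All three constraints are mergeable. Let $R$ be the bad part of a repair instance.

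For item 1, compute a quota tree as above for each coordinate in which $R$ is negative. Each costs at most twice as much as an optimal repair. Their union is a repair, because all other parts are non-negative in all coordinates. Thus $\alpha=2d$.

For item 2, let $V_j$ be the set of vertices of color $j$. The conditions $|K\cap V_j|-a_j|K|\ge0$ and $b_j|K|-|K\cap V_j|\ge0$ are additive in $K$. After clearing denominators, this is item 1 with $d=2q$.

For item 3, give every part its total weight and use the quota $\max_{v\in R}q_v$. Vertices outside $R$ are already satisfied and remain so. Thus $\alpha=2$.
\end{proof}

\section{Capacitated Sum of Trees}\label{sec:cst}

\CstThm*

\subsection{Slack and savings}

For a partition $\cP$ of a set of points, let $N(\cP)=\sum_{K\in\cP}\lceil|K|/U\rceil$. For an edge set $F$, let $N(F)$ be this number for the components of $F$. In this section, $F$ is \emph{feasible} if $N(F)\le k$, and $\opt$ is the minimum cost of a feasible edge set. The following reformulation is the one used in~\cite{GW95} for $n=kU$.

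\begin{lemma}\label{lem:forest}
The optimum of \cst\ is at least $\opt$. Every feasible edge set $F$ can be turned in polynomial time into a solution of \cst\ of cost at most $2c(F)$.
\end{lemma}
\begin{proof}
The spanning trees of the clusters of any solution form a feasible edge set. Conversely, for each component $K$ of $F$, double a spanning tree and shortcut it to a path through $K$. Then cut the path into $\lceil|K|/U\rceil$ subpaths with at most $U$ points each.
\end{proof}

\begin{definition}[Slack, saving tree]
The \emph{slack} of a part $K$ is $s(K)=U\lceil|K|/U\rceil-|K|\in\{0,\dots,U-1\}$. For a collection $W$ of parts, let $s(W)=\sum_{K\in W}s(K)$. Given a partition $\cP$ of $S$, the \emph{saving} of $A\subseteq E[S]$ is $\sav_\cP(A)=N(\cP)-N(\cP\vee A)$. A \emph{saving tree} for $\cP$ is a tree in $G[S]/\cP$ whose nodes have total slack at least $U$.
\end{definition}

Merging a collection $W$ into one part lowers $N$ by exactly $\lfloor s(W)/U\rfloor$. In particular, merging never increases $N$, and a saving tree has saving at least $1$. We write $\texttt{CHEAP}(\cP)$ for the cheapest of the trees obtained from Fact~\ref{fact:quota} with weights $s$, quota $U$, and every possible root. It is a saving tree of at most twice the minimum cost, if one exists.

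\begin{lemma}[Splitting]\label{lem:split}
Let $\sav_\cP(A)=h\ge1$. Then there are at least $h/2$ pairwise disjoint collections $W_i\subseteq\cP$ with the following properties.
\begin{enumerate}
\item $s(W_i)\ge U$, and every part in $W_i$ contains an endpoint of an edge of $A$.
\item Each $W_i$ is visited by a walk in $G[S]/\cP$, and these walks have total length at most $2c(A)$.
\end{enumerate}
Moreover, some saving tree costs at most $\min\{c(A),\,4c(A)/h\}$.
\end{lemma}
\begin{proof}
Consider a component of $A$ in $G[S]/\cP$ with total slack $\sigma\ge U$. It contributes $\lfloor\sigma/U\rfloor$ to $h$. It has at least two nodes, so each of its nodes meets an edge of $A$. Take an Euler tour of a doubled spanning tree, and list the nodes in order of first visit. Cut the list into consecutive blocks, ending a block as soon as its slack reaches $U$.

A completed block has slack less than $2U$, and the remainder of the list has slack less than $U$. If $j$ blocks are completed, then $\sigma<(2j+1)U$, so $\lfloor\sigma/U\rfloor\le2j$. The blocks are visited by disjoint portions of the tour. Taking the completed blocks of all such components proves items 1 and 2.

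The spanning tree of one such component is a saving tree of cost at most $c(A)$. The shortest of the walks contains a saving tree of cost at most $4c(A)/h$.
\end{proof}

\subsection{The algorithm for a fixed price}

Fix a rational $L>0$. We charge a price of $3L$ per cluster, and set $\theta=1/50$.

\begin{lemma}\label{lem:price}
In time polynomial in the size of the instance and the encoding length of $L$, we can find an edge set $F$ with
\[
c(F)+3L\,\bigl(N(F)-k\bigr)\le172\cdot\opt .
\]
\end{lemma}

We use Algorithm~\ref{algo:cst}. The inequality \eqref{eq:cst} that it tests is constructed in the analysis.

\begin{algorithm}[h]
\caption{Rounding or cutting for \cst}\label{algo:cst}
\KwData{An instance, $x\in[0,1]^E$, and $L>0$}
\KwResult{An edge set, or an inequality violated by $x$}
Compute the cores, the regions and $H$ by Lemma~\ref{lem:regions}, with $\theta=1/50$\;
$\cP\leftarrow$ the partition into cores\;
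\ForEach{region $S$, children first}{
  $A_S\leftarrow\emptyset$\;
  \While{$\texttt{\upshape CHEAP}(\cP_S\vee A_S)$ exists and costs at most $L$}{
    add its edges to $A_S$\;
  }
  $\cP\leftarrow\cP\vee A_S$\;
}
\lIf{$x$ violates \eqref{eq:cst}}{\Return the inequality \eqref{eq:cst}}
\Return $F=H\cup\bigcup_SA_S$\;
\end{algorithm}

\subsection{Analysis}

For a region $S$, let $\cP'_S=\cP_S\vee A_S$ be its partition after the \textbf{while} loop, and let $g_S=\sav_{\cP_S}(A_S)$. Every purchase saves at least one cluster, so $c(A_S)\le Lg_S$. Since the loop has stopped,
\begin{equation}\label{eq:stop}
\text{$\cP'_S$ has no saving tree of cost at most $L/2$.}
\end{equation}
We call $S$ \emph{poor} if $g_S\le9$, and \emph{rich} otherwise. For an edge set $T$ and a region $S$ that is closed for $T$, let $h_S=\sav_{\cP_S}(T_S)$. The exchange argument now takes the following form.

\begin{lemma}[Exchange]\label{lem:count}
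For every edge set $T$, the final partition $\cP^*$ satisfies
\[
N(\cP^*)\le N(T)+\sum_{S\text{ closed}}(h_S-g_S).
\]
\end{lemma}
\begin{proof}
During the run, let $T'$ be $T$ minus the shares of the closed regions completed so far. We follow the value $N(\cP\vee T')$. Initially it is at most $N(T)$. At the end $T'=\emptyset$ by Observation~\ref{obs:shares}, and the value is $N(\cP^*)$.

When we process a region that is not closed, $T'$ stays the same and $\cP$ becomes coarser, so the value does not increase. Now consider a closed region $S$. It is a union of parts of $\cP$, no edge of $T'$ leaves it, and $T'\cap E[S]=T_S$ when it is reached. Hence the contribution of $S$ changes from $N(\cP_S)-h_S$ to $N(\cP_S)-g_S$, and nothing changes outside $S$.
\end{proof}

We next bound $h_S-g_S$, first for poor regions and then for rich ones.

\begin{lemma}[Poor regions]\label{lem:poor}
If $S$ is poor and closed for $T$, then
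\[
3L(h_S-g_S)\le60\,c(T_S)-2c(A_S).
\]
\end{lemma}
\begin{proof}
Write $g=g_S$ and $h=h_S$. Suppose that the loop has so far saved $g'$ clusters in $S$. Then $T_S$ has saving at least $h-g'$ for the current partition, since merging never increases $N$. If $g'<h$, the next purchase therefore costs at most $2c(T_S)$, by Lemma~\ref{lem:split}. There are at most $9$ such purchases. There are at most $\max\{g-h,0\}$ other purchases, each of cost at most $L$. Thus
\[
2c(A_S)\le36\,c(T_S)+2L\max\{g-h,0\}.
\]
If $h\le g$, this proves the lemma. If $h>g$, then $T_S$ has saving at least $h-g$ for $\cP'_S$. Lemma~\ref{lem:split} and \eqref{eq:stop} give $4c(T_S)/(h-g)>L/2$. Hence $3L(h-g)\le24\,c(T_S)$, and we add this to the displayed bound.
\end{proof}

\begin{lemma}[Concentration of slack]\label{lem:dense}
For every region $S$ we can compute in polynomial time a collection $\cD_S\subseteq\cP_S$ with $s(\cD_S)\le3g_SU$ and the following property. If $W\subseteq\cP_S$ has $s(W)\ge U$ and is visited by a walk of length at most $L/6$ in $G[S]/\cP_S$, then $s(W\cap\cD_S)>U/2$.
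\end{lemma}
\begin{proof}
Call a part of $\cP'_S$ \emph{old} if it is also a part of $\cP_S$, and \emph{new} otherwise. A new part $Z$ accounts for a saving $g_Z\ge1$, and $\sum_Zg_Z=g_S$. The parts of $\cP_S$ inside $Z$ have total slack less than $(g_Z+1)U\le2g_ZU$. Put all these parts into $\cD_S$. They have total slack at most $2g_SU$.

Next, for each new part $Z$, apply Fact~\ref{fact:quota} in $G[S]/\cP'_S$ with root $Z$ and quota $\lceil U/2\rceil$. Old parts have their slack as weight, and new parts have weight $0$. If a tree $Q_Z$ of cost at most $L/3$ is returned, put its old parts into $\cD_S$. By \eqref{eq:stop}, these have total slack less than $U$. There are at most $g_S$ new parts, so $s(\cD_S)\le3g_SU$.

Let $W$ be as in the statement, and suppose that $s(W\cap\cD_S)\le U/2$. Then $W\setminus\cD_S$ consists of old parts and has slack at least $\lceil U/2\rceil$. View the walk in $G[S]/\cP'_S$. If all parts in $W$ were old, the walk would contradict \eqref{eq:stop}. So it visits some new part $Z$.

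The walk then contains a solution of cost at most $L/6$ to the quota problem of $Z$. Therefore $Q_Z$ costs at most $L/3$, and its old parts belong to $\cD_S$. In particular, they are disjoint from $W\setminus\cD_S$. The union of $Q_Z$ and the walk is connected, costs at most $L/2$, and has slack at least $U$. This contradicts \eqref{eq:stop}.
\end{proof}

For $K\in\cP_S\setminus\{R_S\}$, let $S_K$ be the child of $S$ that contains $K$. For a rich region, define the linear function
\[
\ell_S(z)=\frac2U\sum_{K\in\cD_S\setminus\{R_S\}}s(K)\,z(\partial S_K).
\]
Lemmas~\ref{lem:regions} and~\ref{lem:dense} give $\ell_S(x)\le6\theta g_S$. For a poor region, put $\ell_S=0$.

\begin{lemma}[Rich regions]\label{lem:rich}
If $S$ is rich and closed for $T$, then
\[
h_S\le24\,c(T_S)/L+4+2\ell_S(\one_T).
\]
\end{lemma}
\begin{proof}
Assume that $h_S\ge1$, and apply Lemma~\ref{lem:split} to $\cP_S$ and $T_S$. At most $12\,c(T_S)/L$ of the walks are longer than $L/6$. By Lemma~\ref{lem:dense}, each of the remaining collections $W_i$ has slack more than $U/2$ in $\cD_S$.

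Let $K\ne R_S$ be a part in some $W_i$. It contains an endpoint of an edge of $T_S$. By Observation~\ref{obs:shares}, $S_K$ is not closed, so $\one_T(\partial S_K)\ge1$. The $W_i$ are disjoint and $s(R_S)<U$, so the number of remaining collections is at most $2+\ell_S(\one_T)$. Altogether, $h_S/2\le12\,c(T_S)/L+2+\ell_S(\one_T)$.
\end{proof}

We can now state the inequality tested by Algorithm~\ref{algo:cst}. Let $a_S=2c(A_S)$ if $S$ is poor, and $a_S=3L(g_S-4)$ if $S$ is rich. In both cases $a_S\ge0$. The inequality is
\begin{equation}\label{eq:cst}
3L\bigl(N(\cP^*)-k\bigr)+\sum_S\Bigl[a_S\bigl(1-z(\partial S)\bigr)-6L\,\ell_S(z)\Bigr]\ \le\ 72\,c(z).
\end{equation}
It is linear in $z$ and computable in polynomial time. Its encoding length is polynomial in the sizes of the instance and of $L$.

\begin{proof}[Proof of Lemma~\ref{lem:price}]
\textbf{Validity.} Let $T$ be feasible and $z=\one_T$. For every closed region, Lemmas~\ref{lem:poor} and~\ref{lem:rich} give
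\[
3L(h_S-g_S)+a_S-6L\,\ell_S(\one_T)\le72\,c(T_S).
\]
For a region that is not closed, the bracket in \eqref{eq:cst} is at most $0$. Summing over the closed regions, and using Lemma~\ref{lem:count}, $N(T)\le k$ and Observation~\ref{obs:shares}, we obtain \eqref{eq:cst}.

\textbf{Cost.} Suppose that $x$ satisfies \eqref{eq:cst}. At $z=x$, the bracket of a poor region is at least $2(1-\theta)c(A_S)\ge c(A_S)$. A rich region has $g_S-4\ge0.6\,g_S$, so its bracket is at least
\[
3L\cdot0.6\,g_S\cdot0.98-6L\cdot0.12\,g_S=1.044\,Lg_S\ge c(A_S).
\]
Hence $\sum_Sc(A_S)+3L(N(\cP^*)-k)\le72\,c(x)$. We also have $c(H)\le100\,c(x)$, and $N(F)\le N(\cP^*)$ by Observation~\ref{obs:bottomup}. Therefore
\[
c(F)+3L\bigl(N(F)-k\bigr)\le172\,c(x).
\]
The lemma follows from Lemma~\ref{lem:roc}, with the left-hand side as $\val(F)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cst}}

If the edges of cost zero form a feasible set, we are done by Lemma~\ref{lem:forest}. So assume that $\opt\ge1$, and write $M=172\cdot\opt$. Let $\lambda_j=2^j/n$ and $F_0=\emptyset$. For $j=1,2,\dots$, let $F_j$ be the edge set of Lemma~\ref{lem:price} with $3L=\lambda_j$. For every $j\ge0$,
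\[
c(F_j)+\lambda_j\bigl(N(F_j)-k\bigr)\le M .
\]
The set $F_0$ is infeasible, and $F_j$ is feasible once $\lambda_j>M$. We stop at the first feasible $F_j$, which takes polynomially many steps. Put $\lambda=\lambda_j$, $m=N(F_{j-1})-k\ge1$ and $e=k-N(F_j)\ge0$. Then
\[
c(F_{j-1})+\lambda m/2\le M\qquad\text{and}\qquad c(F_j)\le M+\lambda e .
\]

\textit{Case 1: $e\le8m$.} We take $F=F_j$. Its cost is at most $M+8\lambda m\le17M$.

\textit{Case 2: $e>8m$.} We start from $F=F_{j-1}$. While $F$ is infeasible, we add the tree that \texttt{CHEAP} returns for the components of $F$. This happens at most $m$ times. Each time, $F_j$ has saving more than $e$ for the current components. By Lemma~\ref{lem:split}, the added tree costs at most
\[
\frac{8c(F_j)}{e}\le\frac{8M}{e}+8\lambda\le\frac Mm+8\lambda .
\]
The final cost is at most $c(F_{j-1})+M+8\lambda m\le M+16\bigl(c(F_{j-1})+\lambda m/2\bigr)\le17M$.

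In both cases $F$ is feasible and $c(F)\le2924\cdot\opt$. Lemma~\ref{lem:forest} turns it into a $5848$-approximate solution of \cst. \qed

\end{document}
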